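\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{theorem}

\theoremstyle{change}
\theorembodyfont{\sl}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Lemma}[subsection]{Lemma}
\theorembodyfont{\rmfamily}
\newtheorem{Definition}[subsection]{Definition}
\newtheorem{Remark}[subsection]{Remark}
\makeatletter
\let\c@equation=\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}
\newenvironment{prf}[1]{\trivlist\item[\hskip\labelsep{\bf #1\hspace*{.3em}}]}
{~\hspace{\fill}~$\square$\endtrivlist}
\newenvironment{proof}{\begin{prf}{Proof}}{\end{prf}}

\newcommand{\ol}{\overline}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{\ol{\Q}}
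\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}

\title{The Andr\'e--Oort conjecture mod $p$ for ordinary abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

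\begin{abstract}
We prove the mod $p$ variant of the Andr\'e--Oort conjecture of Edixhoven
and Richard on the ordinary locus of the Siegel modular variety of any
genus, for subvarieties of any dimension. The proof is unconditional, and
gives polynomial bounds for subvarieties that contain only a positive
proportion of each Galois orbit.
\end{abstract}

\section{Introduction}

\begin{Definition}
Fix an integer $g\geq1$, a prime $p$, an integer $N\geq3$ prime to $p$, and
embeddings of $\Qbar$ in $\C$ and in $\Qbar_p$. Let $k=\ol{\F}_p$ be the
residue field of $\Qbar_p$. Let $\cA$ be the moduli scheme over $\Z_{(p)}$
of principally polarised abelian varieties of dimension $g$ with a level $N$
structure (a symplectic similitude), and let $U\subset\cA_k$ be the ordinary
locus.

A CM-point $x\in\cA(\Qbar)$ has a reduction $\bar x\in\cA(k)$. For $e\geq1$,
an \emph{$e$-orbit} is a set $\{\ol{\tau x}:\tau\in\Gal_L\}$, where $x$ is a
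CM-point, $L$ is a number field of degree at most $e$, and
$\Gal_L=\Gal(\Qbar/L)$.

Each $z\in U(k)$ has a Serre--Tate canonical lift $\tilde z$, which is a
CM-point. An irreducible closed subset $Y$ of $U$ is \emph{special} if the
canonical lifts of all its points lie on a special subvariety $\tilde Y$ of
$\cA_{\Qbar}$ with $\dim\tilde Y=\dim Y$. These lifts are then dense in
$\tilde Y$, and $Y$ is an irreducible component of the ordinary locus of the
reduction of~$\tilde Y$.
\end{Definition}

\begin{Theorem}\label{main}
Let $e\geq1$, and let $Z\subset\cA_k$ be the Zariski closure of a union of
$e$-orbits. If $Z_1$ is an irreducible component of $Z$ that meets $U$, then
$Z_1\cap U$ is special. Conversely, every special subvariety of $U$ is the
closure in $U$ of a union of $e$-orbits, for some~$e$.
\end{Theorem}

\begin{Corollary}\label{modular}
Let $Z\subset\A^g_k$ be the Zariski closure of a union of reductions of
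orbits $\Gal_L\,x$, where the $x$ are $g$-tuples of singular moduli and the
degrees $[L:\Q]$ are bounded. Every irreducible component of $Z$ on which no
coordinate is a supersingular constant is an irreducible component of the
reduction of a special subvariety of~$\A^g_{\Qbar}$.
\end{Corollary}

We deduce Theorem~\ref{main} from a uniform statement. For $z\in U(k)$, let
$E_z$ be the reflex field of $\tilde z$. For $Z\subset U$, let $w_Z(z)$ be
the proportion of the points of $\Gal_{E_z}\tilde z$ whose reduction lies in
$Z$. Degrees refer to a projective embedding fixed in \S\ref{sec:cm}.

\begin{Theorem}\label{uniform}
There is a constant $C$, depending only on $g$, $N$, $p$ and the embedding,
with the following property. Let $Z\subset U$ be non-empty, closed and
defined over $\F_p$, and let $0<\eta\leq1$. Then the $\tilde z$ with
$w_Z(z)\geq\eta$ lie on a finite union of special subvarieties of dimension
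at most $\dim Z$, of total degree at most $(2\deg Z/\eta)^C$.
\end{Theorem}

In particular, if no special subvariety of dimension less than $\dim U$
contains infinitely many terms of a sequence $\tilde z_i$, then
$w_Z(z_i)\to0$ for every nowhere dense closed $Z\subset U$.

\begin{Remark}
Edixhoven and Richard \cite[Thm.~1.2]{ER} proved Corollary~\ref{modular} for
curves in $\A^2$ and $L=\Q$, under GRH for quadratic fields. (The curves that
we exclude are fibres of a projection.) Their last remark predicts the case
of other number fields. They need GRH only to find a small split prime, so
the zero-free half-plane announced in \cite{OA} would make their theorem
unconditional; see also \cite{FSW}. We use no such half-plane.

Richard \cite{Ri} treats $\A^1$ with varying $p$, and Baldi, Richard and
Ullmo \cite{BRU} prove the analogue for torsion points on abelian schemes.
Jiang \cite{Ji} studies a different mod $p$ Andr\'e--Oort problem, in which
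special subvarieties of positive dimension replace the Galois orbits. We know
of no earlier version of Theorem~\ref{main} for $g\geq2$ outside products of
modular curves.

Our results are for fixed $p$, and $C$ is not effective. We do not classify
the components of $Z$ that miss $U$. Remark~\ref{counter} shows that they
need not be components of reductions of special subvarieties, so the
hypothesis that $Z_1$ meets $U$ cannot be dropped.
\end{Remark}

\section{Some facts on CM abelian varieties}\label{sec:cm}

Let $\cA^*$ be the minimal compactification of $\cA$ \cite[Ch.~V]{FC}. We
embed it in $\P^n$ over $\Z_{(p)}$ by a power of the Hodge bundle, in such a
way that some of the coordinates cut out the union of the boundary and the
non-ordinary locus. A \emph{chart} is the affine open where one of these
coordinates is invertible. The special fibres of the charts cover $U$. A
Hecke correspondence extends to a finite correspondence on $\cA^*_\Q$ on
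which the two pull-backs of $\cO(1)$ are isomorphic. If it is prime to $p$,
the same holds over~$\Z_{(p)}$.

The degree of a subvariety is the sum of the degrees of the closures in
$\P^n$ of its geometric components. We use B\'ezout's inequality, and the
fact that a closed set of degree at most $\delta$ is cut out by forms of
degree $\delta$. If $V\subset\cA_{\Qbar}$ has pure dimension $d$, then its
reduction $V_k$ has pure dimension $d$ and degree at most $\deg V$. Implied
constants depend only on $g$, $N$, $p$ and the embedding. We write $\hgt$ for
the absolute logarithmic Weil height.

Let $s=[h,b]$ be a CM-point of a Shimura variety defined by a subdatum of the
Siegel datum. Let $L_s$ be the splitting field of the Mumford--Tate torus of
$h$. Like the splitting field of any torus in $\GSp_{2g}$, it is Galois over
$\Q$ of degree at most $(2g)!$. It contains the reflex field $E_s$, over
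which the Hodge cocharacter $\mu_h$ is defined. Let $L\supset E_s$ be a
number field. By the reciprocity law \cite[\S12]{Mi}, $\Gal_L$ acts on the
orbit of $s$ through an abelian quotient, and for almost all primes $\lambda$
of $L$ of degree one
\begin{equation}\label{recip}
\Frob_\lambda^i\,[h,b]=[h,\mu_{h,\lambda}(\ell)^i\,b]\qquad(i\in\Z).
\end{equation}
Here $\ell$ is the prime below $\lambda$, and $\mu_{h,\lambda}$ is the base
change of $\mu_h$ to the completion $\Q_\ell$ of $L$ at $\lambda$. The
element $\Frob_\lambda$ is arithmetic or geometric, according to one's
convention for canonical models. By Chebotarev's theorem, every
$\tau\in\Gal_L$ acts on finitely many given points of this kind as
$\Frob_\lambda$, for infinitely many~$\lambda$.

Let $W=W(k)$, let $\Fr$ be the Frobenius map of $U(k)$, and fix a lift
$\sigma\in\Gal(\Qbar_p/\Q_p)$ of the Frobenius of $k$. For canonical lifts we
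refer to \cite{dJN,Mo}. We have $\tilde z\in\cA(W)$, and $\sigma\tilde z$ is
the canonical lift of $\Fr(z)$. All endomorphisms lift to $\tilde z$, and
lifting commutes with isogenies prime to $p$. We write $L_z$ for
$L_{\tilde z}$. The CM type of $\tilde z$ is given by the eigenvalues of
Frobenius of positive $p$-adic valuation, so $\sigma\in\Gal_{E_z}$.

For $\tau\in\Gal_{E_z}$, (\ref{recip}) shows that $\tau\tilde z$ is the
canonical lift of a point, which we call $\tau z$. It has the same fields
$E_z$ and $L_z$. If $x$ is any CM-point with $\bar x=z$, then the
Serre--Tate parameter of $x$ is torsion, so multiplication by some power of
$p$ lifts to an isogeny from $x$ to $\tilde z$. Applying (\ref{recip}) to
both points gives
\begin{equation}\label{anylift}
\ol{\tau x}=\tau z\qquad(\tau\in\Gal_{E_z}).
\end{equation}

We will use the Andr\'e--Oort conjecture for $\cA_{\Qbar}$, proved by
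Tsimerman \cite{Ts}, and the following consequence of his estimates.

\begin{Lemma}\label{height}
For $\eps>0$ and all CM-points $x$, we have
$\hgt(x)\ll_\eps[\Q(x):\Q]^\eps$.
\end{Lemma}
\begin{proof}
Let $A$ be the abelian variety of $x$, and $R$ the centre of $\End(A)$. By
\cite[\S\S3--5]{Ts} we have $|\disc R|\ll[\Q(x):\Q]^{O(1)}$, and a simple
abelian variety of dimension at most $g$ with CM by the maximal order of $E$
has Faltings height $O_\eps(|\disc E|^\eps)$. Passing from $R$ to the maximal
order gives an isogeny of degree $|\disc R|^{O(1)}$ from $A$ to a product of
such varieties. So the Faltings height of $A$ is $O_\eps(|\disc R|^\eps)$.
Conclude by Faltings's comparison with the Weil height \cite{Fa}.
\end{proof}

\section{Some facts about the lift of Frobenius}

Let $\cI$ be the moduli scheme of pairs $(A,D)$, with $A$ in $\cA$ and $D$ a
maximal isotropic finite flat subgroup of $A[p]$. The maps
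$q_0(A,D)=A$ and $q_1(A,D)=A/D$ to $\cA$ are finite \'etale over $\Q$.
Subgroups of multiplicative type deform uniquely, so $q_0$ is also \'etale at
the points where $A$ is ordinary and $D$ is the kernel of Frobenius. Hence
$q_0$ has a section over the formal completion of $\cA$ along the ordinary
locus. Composing it with $q_1$ gives a finite endomorphism $\phi$ of this
formal scheme that lifts Frobenius.

We have $\phi(\tilde z)=\sigma\tilde z$. If $\Fr^a(z)=z$, then $\phi^a$
contracts the residue disc of $z$, since it lifts $\Fr^a$. So the iterates
under $\phi^a$ of any point of this disc converge to~$\tilde z$.

Let $t=(t_1,\dots,t_n)$ be the affine coordinates on a chart. Write
$\cF(a,b)$ for the set of series $\sum_{s\geq0}p^sf_s(t)$ with
$f_s\in\Z_p[t]$ and $\deg f_s\leq a+bs$. Then
$\cF(a,b)\cF(a',b)\subset\cF(a+a',b)$.

\begin{Lemma}\label{growth}
There is a constant $c_0$ such that each $t_i\circ\phi^j$ is given by a
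series in $\cF(p^j,c_0p^j)$.
\end{Lemma}
\begin{proof}
Let $\Spec(R)$ be the chart, and $R^\dagger$ the weak $p$-adic completion of
$R$, that is, the image of the union of the $\cF(a,b)$. The pair
$(R^\dagger,pR^\dagger)$ is henselian \cite{Et}. So the section of $q_0$ is
defined over $R^\dagger$, and $t_i\circ\phi\in t_i^p+pR^\dagger$. Hence
$t_i\circ\phi\in\cF(p,c_0)$ for some $c_0$. Substituting these series in a
polynomial of degree $a+bs$ gives an element of $\cF(pa+pbs,c_0)$. So
composition with $\phi$ maps $\cF(a,b)$ to $\cF(pa,\max(pb,c_0))$, and the
lemma follows by induction.
\end{proof}

Let $V$ be an irreducible closed subset of $\cA_\Q$; it need not be
geometrically irreducible. A \emph{canonical component} of $V$ is a special
$Y\subset U$ such that $\tilde Y$ is a geometric component of $V$. The
canonical components are among the components of $V_k\cap U$, and $\Fr$
permutes them.

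Let $\fV$ be the formal completion along $U$ of the closure of $V$ in
$\cA_W$. A \emph{branch} of $V$ is an irreducible component of $\fV$, that
is, the image of a connected component of its normalisation. By excellence, a
branch is flat over $W$, and its reduced special fibre is a union of
components of $V_k\cap U$. A point of $\fV(W)$ at which $V$ is smooth lies on
exactly one branch.

The next lemma combines the use of $\phi$ in \cite{dJN,Mo} with the method of
intersecting with a Hecke translate \cite{Ed}. It relies on Noot's theorem
\cite[Thm.~3.7]{No}: after a finite extension of $W$, the formal completion
at an ordinary point of the closure of a special subvariety is a finite union
of torsion translates of formal subtori of the Serre--Tate torus.

\begin{Lemma}\label{branch}
There is a dense smooth open $V^\circ\subset V$, defined over $\Q$, with
$\deg(V-V^\circ)\ll(\deg V)^2$, such that every $z$ with
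$\tilde z\in V^\circ$ lies on exactly one canonical component $Y_z$ of $V$.
Moreover, $Y_z$ is smooth at~$z$.
\end{Lemma}
\begin{proof}
Let $d=\dim V$. A generic projection of $V$ onto a hypersurface shows that
the singular locus of $V$ lies in a proper hypersurface section of degree at
most $(\deg V)^2$. We obtain $V^\circ$ by removing this section, and the
images under $q_0$ of the components of $q_0^{-1}V\cap q_1^{-1}V$ of
dimension less than $d$. The degree bound follows from B\'ezout's inequality.

Let $\tilde z\in V^\circ$. Let $\fB$ be the branch and $T$ the geometric
component of $V$ through $\tilde z$. Then $T$ is defined over $W[1/p]$ and
contains the generic fibre of $\fB$. As $\phi(\tilde z)=\sigma\tilde z$ is in
$V$, the section of $q_0$ sends $\tilde z$ to a point of
$q_0^{-1}V\cap q_1^{-1}V$. By the choice of $V^\circ$, the unique component
of $q_0^{-1}V$ through this point lies in $q_1^{-1}V$. So $\phi$ maps $\fB$
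into the branch through $\sigma\tilde z$. Since $\sigma\tilde z$ is again in
$V^\circ$ we may repeat this, and $\phi^a(\fB)\subset\fB$ if $\Fr^a(z)=z$.

By flatness, any $k$-point $y$ of $\fB$ lifts to a point of $\fB$ over a
finite extension of $W$. The iterates of this point under a suitable power of
$\phi^a$ converge to $\tilde y$, so $\tilde y\in\fB$. Since $\fB_k$ has
dimension $d$, these CM-points are dense in $T$. Hence $T$ is special, and
all components of $\fB_k$ are canonical.

By Noot's theorem, the completion of $\fB$ at $z$ is a finite union of
torsion translates of formal tori of dimension $d$. The map
$\phi^a\colon\fB\to\fB$ is finite, hence surjective, and it is bijective on
$k$-points. So it permutes these translates. Each of them is then stable
under a power of $\phi^a$, and therefore contains $\tilde z$. As $V$ is
smooth at $\tilde z$, there is only one, and it is a formal torus. Thus the
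reduced special fibre of $\fB$ is smooth at~$z$.

Finally, let $Y$ be any canonical component through $z$. Choose $y\in Y$ with
$\tilde y\in V^\circ$ and lying on no other component of $V_k$. The branch
through $\tilde y$ has $Y$ in its special fibre, so it contains $\tilde z$ by
what we have proved. It is therefore $\fB$, and $Y$ is the unique component
of $\fB_k$ through~$z$.
\end{proof}

It follows that an irreducible closed $Y\subset U$ is special as soon as the
lifts of a dense subset of $Y$ lie on a variety of dimension $\dim Y$. So
special subvarieties are preserved, component by component, by changes of
level and Hecke correspondences that are prime to~$p$.

\section{An auxiliary polynomial}

We now turn a congruence into an equation in characteristic zero. Playing a
Frobenius congruence against a height bound is an idea of Dobrowolski
\cite{Do}. The point here is that the monomials in the coordinates of
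$\tilde z,\sigma\tilde z,\dots,\sigma^{m-1}\tilde z$ with exponents less than
$p$ give all the monomials in the coordinates of $z$ with exponents less than
$p^m$, while their heights grow only linearly in~$m$.

\begin{Proposition}\label{aux}
Let $H\geq2$. Let $V\subset\cA_\Q$ be irreducible and closed, and let
$Z\subset U$ be closed and defined over $\F_p$. Assume that $\dim Z<\dim V$
and that $V$ and $Z$ have degree at most $H$. There is a closed
$V'\subsetneq V$, defined over $\Q$ and of degree at most $H^{O(1)}$, that
contains every $\tilde z\in V$ with $\hgt(\tilde z)\leq H$ and
$w_Z(z)\geq1/H$.
\end{Proposition}
\begin{proof}
We may assume that $Z$ is not empty. Put $d=\dim Z+1$ and
$r=\lceil C_1H^3\rceil$, with $C_1$ a large constant. Fix a chart, let $Z^0$
be the part of $Z$ in it, and choose $d$ of its coordinates, say
$t_1,\dots,t_d$. The number of such choices is bounded.

\smallskip\noindent\emph{Counting conditions.}
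Take $u\ll\log H$ with $p^u>H+1$. Cutting $d-1$ times by hyperplanes, each of
which has to avoid at most $H$ components, we find linear coordinates
$v_1,\dots,v_n$ over $\F_{p^u}$ such that the closure of $Z^0$ in $\P^n$ has
no point at infinity with $v_1=\dots=v_{d-1}=0$. Put
$\delta=\lfloor H\rfloor$. For $d\leq i\leq n$ there is then a polynomial
$\psi_i(v_1,\dots,v_{d-1},v_i)$ of total degree $\delta$, containing the
monomial $v_i^\delta$ with coefficient $1$, that vanishes on $Z^0$. Lift the
$v_i$ and $\psi_i$ to $W(\F_{p^u})$, keeping this shape.

For $z\in Z^0(k)$ we have $\psi_i(\tilde z)^r\equiv0\pmod{p^r}$. Division by
the $\psi_i^r$ does not increase total degrees, and leaves a remainder of
degree less than $r\delta$ in each of $v_d,\dots,v_n$. So the polynomials in
$\Z_p[t]$ of degree at most $D$ define at most
\begin{equation}\label{count}
p^{\,ru(D+1)^{d-1}(rH)^n}
\end{equation}
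different functions $Z^0(k)\to W/p^rW$ by evaluation at canonical lifts.

\smallskip\noindent\emph{Construction.}
For $m\geq1$, consider the $p^{md}$ monomials in variables $t_{ij}$
($1\leq i\leq d$, $0\leq j<m$) with all exponents less than $p$. Substitute
$t_{ij}=t_i\circ\phi^j$. By Lemma~\ref{growth} the results lie in
$\cF(dp^m,c_0p^m)$. Modulo $p^r$ they are therefore polynomials of degree at
most $D=(d+c_0r)p^m$. For some $m$ with $p^m\leq(rH)^{O(1)}$, the number
$2^{p^{md}}$ of sums of distinct monomials exceeds (\ref{count}). The
difference of two such sums is a non-zero polynomial $P(t_{ij})$, with
coefficients in $\{0,\pm1\}$, for which $\Phi=P(t_i\circ\phi^j)$ satisfies
\begin{equation}\label{small}
\Phi(\tilde z)\equiv0\pmod{p^r}\qquad\text{for all }z\in Z^0(k).
\end{equation}
Modulo $p$ we have $\Phi=P(t_i^{p^j})$. By uniqueness of expansions in base
$p$, this is a non-zero polynomial in $t_1,\dots,t_d$.

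Let $\cI_m$ be the variety over $\Q$ of chains $A_0\to\dots\to A_{m-1}$ of
isogenies in $\cI$, with its projections $q_j$ to $\cA_\Q$. These are finite
of degree $p^{O(m)}$, and the $q_j^*\cO(1)$ are isomorphic on the
compactification. So $P$, made homogeneous, is a section of
$q_0^*\cO(md(p-1))$. Take the components of $q_0^{-1}V$ on which this section
is not zero, and project its zeros on them to $V$. Let $V'$ be the union of
these images, over all choices of a chart and of $d$ coordinates. Then
$V'\neq V$, and $\deg V'\leq m\,p^{O(m)}\deg V\leq H^{O(1)}$.

\smallskip\noindent\emph{Vanishing.}
Let $z$ be as in the statement. Choose a chart with
$w_{Z^0}(z)\geq1/((n+1)H)$. After replacing $z$ by some $\tau z$, we may
assume that $z$ is in this chart. Choose an irreducible component
$\mathfrak C$ through $\tilde z$ of the restriction of $\fV$ to the chart. As
$\mathfrak C_k$ has dimension $\dim V\geq d$, we can choose $d$ coordinates
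that are algebraically independent on one of its components. For the
corresponding $P$, the function $\Phi$ is not zero on $\mathfrak C$. The
chain of isogenies $(1,\phi,\dots,\phi^{m-1})$ maps the generic fibre of
$\mathfrak C$ into one component of $q_0^{-1}V$, and $P$ is not zero on that
component. So it suffices to show that
\[
\alpha:=\Phi(\tilde z)=P\bigl(t_i(\sigma^j\tilde z)\bigr)
\]
is zero.

All the $\sigma^j\tilde z$ have height at most $H$. Hence
\[
\hgt(\alpha)\leq md\log p+md(p-1)H\ll H\log(rH).
\]
For $\tau\in\Gal_{E_z}$ we have
$\tau\sigma^j\tilde z=\sigma^j\tau\tilde z$. If $\tau z\in Z^0$, this gives
$\tau\alpha=\Phi(\tau\tilde z)$, which is divisible by $p^r$ by
(\ref{small}). Such $\tau$ form a subset of $\Gal_\Q$ of Haar measure
$\gg1/H$. If $\alpha\neq0$, it follows that
$\hgt(\alpha)=\hgt(1/\alpha)\gg r/H$. For $C_1$ large enough the two bounds
contradict each other.
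\end{proof}

For $Z\subset U$ closed, let $Z_V$ denote the union of the canonical
components of $V$ that are contained in~$Z$.

\begin{Corollary}\label{list}
There is a constant $C_2$ with the following property. Let $Z\subset U$ be
closed and defined over $\F_p$, and let $H\geq\max(2,\deg Z)$. There is a
finite set $\cV_H$ of irreducible closed subsets of $\cA_\Q$, with sum of
degrees at most $H^{C_2}$, such that for every $z$ with
$\hgt(\tilde z)\leq H$ some $V\in\cV_H$ satisfies
\[
\tilde z\in V^\circ\quad\text{and}\quad w_{Z_V}(z)\geq w_Z(z)-1/H.
\]
\end{Corollary}
\begin{proof}
We start our list with the components of $\cA_\Q$. Given $V$ in the list, let
$Z'$ be the union of the $Z\cap Y$, for the canonical components $Y$ of $V$
not contained in $Z$. It is defined over $\F_p$, has dimension less than
$\dim V$, and has degree at most $H\deg V$. Apply Proposition~\ref{aux} to
$V$ and $Z'$ with the bound $H\deg V$, and add to the list the components of
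$V'\cup(V-V^\circ)$. Dimensions drop, so this stops after a bounded number of
rounds. Each round raises the bound for the total degree to a bounded power.

Given $z$, take $V$ in the list of least dimension with $\tilde z\in V$. Then
$\tilde z\in V^\circ-V'$, so $w_{Z'}(z)<1/H$. By Lemma~\ref{branch}, every
$\tau z$ that lies in $Z$ lies in $Z_V\cup Z'$.
\end{proof}

\section{Hecke correspondences and Zarhin's theorem}\label{sec:hecke}

The group $\Gal_\Q$ does not act on subvarieties of $U$. We show here that
there is nevertheless a Galois action on canonical components.

Let $V\subset\cA_\Q$ be irreducible and closed, of dimension $d\geq1$, with a
special geometric component $T$. Write $T$ as the image of $X^+\times\{a\}$.
Here $(G,X)$ is a Shimura subdatum whose generic Mumford--Tate group is $G$,
and $a\in\GSp_{2g}(\hat\Z)$ is trivial at the primes not dividing $N$. Let
$K(N)$ be the principal congruence subgroup, let $S$ be the Shimura variety
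of $(G,X)$ of level $G(\A_f)\cap K(N)$, and put $f[h,b]=[h,ba]$. The map
$f\colon S\to\cA_{\Qbar}$ is finite. It is defined over the reflex field of
$(G,X)$, which lies in the reflex field of every CM-point of $S$. Let $L_G$
be the splitting field of some maximal torus of~$G$.

For a prime $\ell\nmid Np$ we use a subscript $j$ for objects of level
$N\ell^j$, and a subscript $\infty$ for their projective limit. Put
$G(\Z_\ell)=G(\Q_\ell)\cap\GSp_{2g}(\Z_\ell)$. The following lemma is a
variant of \cite[Lemma~2.2]{UY}.

\begin{Lemma}\label{inject}
Each $S_j$ maps birationally onto its image. An element of
$\GSp_{2g}(\Z_\ell)$ that sends a Hodge generic point of $f(S_\infty)$ into
$f(S_\infty)$ lies in $G(\Z_\ell)$.
\end{Lemma}
\begin{proof}
Suppose that $\gamma h_1=h_2$ and $\gamma b_1u=b_2$, with $h_i\in X$,
$b_i\in G(\A_f)$, $\gamma\in\GSp_{2g}(\Q)$, $u\in K(N)$, and $h_1$ Hodge
generic. Both claims follow if we show that $\gamma\in G(\Q)$. Now $\gamma$
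normalises $G$, and its image $\bar\gamma$ in the quotient of the normaliser
by $G$ is that of $u^{-1}$. Also $\gamma$ is the product of an element of
$G(\R)$ and an element of the stabiliser of $h_1$, which is compact modulo
scalars. So $\bar\gamma$ is a rational point of a compact adelic group, and
has finite order. As $K(N)$ is neat, $\bar\gamma=1$.
\end{proof}

Let $\Pi$ be the set of compatible systems $Y_\infty=(Y_j)$ of special
subvarieties $Y_j\subset U_j$ of dimension $d$ with
$\tilde Y_j\subset f(S_j)$. The group $G(\Q_\ell)$ acts on $\Pi$ through the
Hecke action on $U_\infty$. Every special $Y\subset U$ of dimension $d$ with
$\tilde Y\subset f(S)$ is the $Y_0$ of such a system: take any system of
components above $Y$, and move it by $\GSp_{2g}(\Z_\ell)$. By
Lemma~\ref{inject}, the stabiliser of $Y_\infty\in\Pi$ in
$\GSp_{2g}(\Z_\ell)$ lies in $G(\Z_\ell)$.

If $G$ is split over $\Q_\ell$, we write $G(\Q_\ell)^+$ for the subgroup
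generated by the root groups. It is the image of the simply connected cover
of $G^{\der}$, and it contains all commutators of $G(\Q_\ell)$. The next
proof follows the pattern of Chai's work on Hecke-invariant subvarieties
\cite{Ch}, see also \cite{vH}. We make no assumption on $G$ at~$p$.

\begin{Theorem}\label{monodromy}
If $G$ is split over $\Q_\ell$, then $G(\Q_\ell)^+$ acts trivially on $\Pi$.
\end{Theorem}
\begin{proof}
Let $D$ be the stabiliser of $Y_\infty$ in $G(\Q_\ell)$. Its open subgroup
$\Gamma=D\cap G(\Z_\ell)$ is the geometric monodromy group of the $\ell$-adic
Tate module on the smooth locus of $Y_0$. There are finitely many
possibilities for $Y_0$, and by Lemma~\ref{inject} two elements of $\Pi$ with
the same $Y_0$ differ by an element of $G(\Z_\ell)$. So
$G(\Q_\ell)=\Omega D$ with $\Omega$ compact.

Let $\fn$ and $\fg$ be the Lie algebras of $\Gamma$ and $G^{\der}(\Q_\ell)$.
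By Deligne's semisimplicity theorem for the geometric monodromy of a pure
sheaf \cite[1.3.9, 3.4.12]{De}, $\fn$ is semisimple; hence $\fn\subset\fg$.
The group $D$ normalises $\fn$ and preserves its Killing form, so it fixes a
generator $v$ of $\bigwedge^{\dim\fn}\fn$ up to sign. Thus $G(\Q_\ell)v$ is
bounded. A bounded polynomial on $\Q_\ell$ is constant, so the root groups
fix $v$. Therefore $\fn$ is an ideal of~$\fg$.

Let $A$ be the geometric generic fibre of the universal family over $Y_0$. We
claim that $\End(A)$, acting on $\Q_\ell^{2g}$, commutes with $G$. An element
of $\End(A)$ is defined over a dense open subset of some $Y_j$. Its
specialisations lift to the canonical lifts, which are dense in $\tilde Y_j$,
and they all have the same Rosati norm. The endomorphisms of that norm are
parametrised by a scheme that is finite and unramified over $S_j$. At a point
outside the images of its non-dominant components, each of them extends to a
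neighbourhood, and so commutes with the generic Mumford--Tate group. This
proves the claim.

Suppose that a simple ideal $\fg_1$ of $\fg$ is not contained in $\fn$. Then
$\Gamma$ acts on $\fg_1$ through a finite quotient. Choose a smooth point
$y\in Y_0(\F_q)$. For suitable $q$, its Frobenius element $\pi$ lies in the
Mumford--Tate torus of $\tilde y$, so it is a semisimple element of
$G(\Q_\ell)$. Hence $\pi$ fixes some $\xi\neq0$ in $\fg_1$. The arithmetic
monodromy group is topologically generated by its normal subgroup $\Gamma$
and $\pi$, so an open subgroup of it fixes $\xi$. By Tate's conjecture for
endomorphisms of abelian varieties over finitely generated fields of
characteristic $p$, a theorem of Zarhin and Mori (see \cite{Za}), we get
$\xi\in\End(A)\otimes\Q_\ell$. By the claim, $\xi$ is central in $\fg$, which
is absurd. So $\fn=\fg$, and $D$ contains an open subgroup of
$G^{\der}(\Q_\ell)$.

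Let $u$ be in a root group, and choose $\gamma_i\in G(\Q_\ell)$ with
$\gamma_iu\gamma_i^{-1}\to1$. Write $\gamma_i=\omega_i\delta_i$ with
$\omega_i\in\Omega$ and $\delta_i\in D$. Then
$\delta_iu\delta_i^{-1}\to1$ in $G^{\der}(\Q_\ell)$. These elements are
eventually in $D$, and so $u\in D$.
\end{proof}

Let $y\in U(k)$ be such that $\tilde y\in V^\circ$ and
$\tilde Y_y\subset f(S)$. By Lemma~\ref{inject}, one component of $S$ maps
onto $\tilde Y_y$, and it has a unique point $s_y$ above the smooth point
$\tilde y$. We have $s_{\tau y}=\tau s_y$ for $\tau\in\Gal_{E_y}$.

\begin{Lemma}\label{action}
Write $s_y=[h,b]$. Let $L\supset L_GL_y$ be a Galois number field, and
$\lambda$ a prime of $L$ of degree one, outside a finite set. Suppose that
$\tau\in\Gal_L$ acts on $s_y$ as $\Frob_\lambda^i$. If $Y_\infty\in\Pi$ lies
above $Y_y$, then $Y_{\tau y}$ is the image in $U$ of
$Y_\infty\,\mu_{h,\lambda}(\ell)^i$.
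\end{Lemma}
\begin{proof}
The prime $\ell$ splits completely in $L$, so $G$ is split over $\Q_\ell$.
Choose a point of $Y_\infty$ above $y$. Its canonical lift is $f(s_\infty)$,
with $s_\infty=[h,b']\in S_\infty$ above $s_y$. By (\ref{recip}), $\tau s_y$
is the image of $s_\infty\gamma$, where
$\gamma=(b'_\ell)^{-1}\mu_{h,\lambda}(\ell)^i\,b'_\ell$. So the image $Y'$ of
$Y_\infty\gamma$ in $U$ contains $\tau y$, and $\tilde Y'$ is the image of
the component of $S$ through $\tau s_y$, which is $\tau\tilde Y_y$. Hence
$Y'$ is a canonical component of $V$, and $Y'=Y_{\tau y}$. Finally
$Y_\infty\gamma=Y_\infty\,\mu_{h,\lambda}(\ell)^i$ by
Theorem~\ref{monodromy}.
\end{proof}

\begin{Corollary}\label{together}
Let $\tilde y$ and $\tilde z$ be in $V^\circ$, with $Y_y=Y_z$ and
$\tilde Y_z\subset f(S)$. Then $Y_{\tau y}=Y_{\tau z}$ for all $\tau$ that
fix $L_GL_yL_z$.
\end{Corollary}
\begin{proof}
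Choose $\lambda$ such that $\tau$ acts as $\Frob_\lambda$ on both
$s_y=[h,b]$ and $s_z=[h',b']$. The cocharacters $\mu_{h,\lambda}$ and
$\mu_{h',\lambda}$ are conjugate over $\Qbar_\ell$. As $G$ is split over
$\Q_\ell$, they are conjugate under $G(\Q_\ell)$. Their values at $\ell$
therefore differ by a commutator. Apply Lemma~\ref{action} and
Theorem~\ref{monodromy}.
\end{proof}

\section{Points of small degree}

Corollary~\ref{list} only sees points of small height. We find such points on
canonical components by counting. A canonical component may have a very large
field of definition, so we first twist Frobenius by a central Hecke operator.
For $Q$ a power of $p$, we write $\Fr_Q\colon Y\to Y^{(Q)}$ for the relative
Frobenius.

\begin{Lemma}\label{LW}
Let $Y\subset\P^n_k$ be irreducible and closed, of dimension $d\geq1$ and
degree at most $\delta$, with normalisation $Y^\nu$. Let
$\theta\colon Y^\nu\to(Y^\nu)^{(Q)}$ be an isomorphism with
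$\theta^*\cO(1)\cong\cO(1)$. Let $Y^\flat$ be a set of smooth points of $Y$
that contains all points outside some hypersurface of degree at most $\delta$
not containing $Y$. If $Q/\delta^{10}$ is larger than a constant depending
only on $d$, then the number of $y\in Y^\flat$ with $\theta(y)=\Fr_Q(y)$ is
between $Q^d/2$ and~$2Q^d$.
\end{Lemma}
\begin{proof}
Base change followed by $\theta^*$ is a $Q$-linear bijection of
$H^0(Y^\nu,\cO(1))$. By Lang's theorem it has a basis of fixed vectors. The
map $\iota$ to projective space given by this basis satisfies
$\iota^{(Q)}\circ\theta=\iota$, so its image $Y'$ is defined over $\F_Q$. The
map $Y^\nu\to Y$ is $\iota$ followed by a linear projection whose centre
misses $Y'$. So $\deg Y'=\deg Y$, and $Y'\to Y$ is an isomorphism over the
smooth locus. There, $\theta(y)=\Fr_Q(y)$ if and only if $\iota(y)$ is
$\F_Q$-rational.

By \cite[Thm.~7.1]{CM}, a geometrically irreducible affine variety over
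$\F_Q$ of dimension $d$ and degree at most $\delta$ has
$Q^d+O(\delta^5Q^{d-1/2})$ rational points if $Q>2(d+1)\delta^2$, with an
absolute implied constant. By B\'ezout's inequality, a proper section of $Y'$
by a hypersurface of degree at most $\delta$ has at most $2\delta^2Q^{d-1}$
rational points. The lemma follows.
\end{proof}

Put $e_0=((2g)!)^3$ and $\kappa=1/(4e_0)$.

\begin{Proposition}\label{smallpoint}
Let $V\subset\cA_\Q$ be irreducible and closed, let $B\subsetneq V$ be closed
and defined over $\Q$, and let $\Delta\geq\max(2,\deg V,\deg B)$. Let $\cY$
be a union of canonical components of $V$, and let $\tilde z\in V^\circ$.
Then there is a $y\in U(k)$ with
\[
\tilde y\in V-B,\qquad[\Q(\tilde y):\Q]\leq\Delta^{O(1)},\qquad
w_{\cY}(y)\geq\kappa\,w_{\cY}(z).
\]
\end{Proposition}
\begin{proof}
If $\dim V=0$, take $y=z$. Otherwise we use the notation of
\S\ref{sec:hecke}, with $T=\tilde Y_z$. We enlarge $B$ by $V-V^\circ$, so
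that $\deg B\ll\Delta^2$. Put $L=L_GL_z$ and $w=w_\cY(z)$. After replacing
$z$ by a point of $\Gal_{E_z}z$, we may assume that a proportion at least $w$
of $\Gal_L\,z$ lies in~$\cY$.

Let $\Theta=\{Y_{\tau z}:\tau\in\Gal_L\}$, a set of at most $\Delta$
canonical components. By Corollary~\ref{together}, the rule
$\tau Y_{z'}=Y_{\tau z'}$, for $z'\in\Gal_L\,z$, defines a transitive action
of $\Gal_L$ on $\Theta$. So a proportion at least $w$ of the members of
$\Theta$ are contained in~$\cY$.

\smallskip\noindent\emph{The twist.}
Choose $1\leq\beta\leq e_0$ with $\sigma^\beta\in\Gal_L$. Write $s_z=[h,b]$,
and choose $\lambda$ such that $\sigma^\beta$ acts as $\Frob_\lambda$ on
$\Gal_L\,s_z$. Consider the isogeny to $G$ from the product of its connected
centre and the simply connected cover of $G^{\der}$. Its kernel embeds in the
centre of that cover, so its degree $\rho$ is at most $2^g$. The cocharacter
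$\mu_{h,\lambda}^\rho$ lifts along it. Hence
$\mu_{h,\lambda}(\ell)^\rho\in c_1G(\Q_\ell)^+$ for some central
$c_1\in G(\Q_\ell)$. For an integer $i\geq1$, to be chosen below, put
\[
c=c_1^i,\qquad Q=p^{\beta\rho i},\qquad\sigma_Q=\sigma^{\beta\rho i}.
\]
Being central, $c$ acts on $S$, by an automorphism defined over the reflex
field.

Let $Y\in\Theta$, and let $Y_\infty\in\Pi$ lie above it. By
Lemma~\ref{action} and Theorem~\ref{monodromy}, the image of $Y_\infty c$ in
$U$ is $\Fr_Q(Y)=Y^{(Q)}$. The stabilisers of $Y_\infty$ and $Y_\infty c$ in
$\GSp_{2g}(\Z_\ell)$ lie in $G(\Z_\ell)$, so they commute with $c$. Hence the
image of $Y_\infty$ in the Hecke correspondence of $c$ is birational to both
$Y$ and $Y^{(Q)}$. Its closure in the compactified correspondence is finite
over the closures of both. So $c$ induces an isomorphism $\theta$ between the
normalisations of these closures, with $\theta^*\cO(1)\cong\cO(1)$.

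\smallskip\noindent\emph{The count.}
Let $Y^\flat=\{y\in Y:\tilde y\notin B\}$. These points are smooth by
Lemma~\ref{branch}. They include all points of the closure of $Y$ that lie in
$U-B_k$, hence all points outside a suitable hypersurface of degree
$O(\Delta^2)$. For $y\in Y^\flat$, the images in $U$ of $\theta(y)$ and
$\Fr_Q(y)$ have canonical lifts $f(s_yc)$ and $f(\sigma_Qs_y)$. The points
$s_yc$ and $\sigma_Qs_y$ lie on the component of $S$ above $\tilde Y^{(Q)}$,
and the second lies above a smooth point of $V$. So $\theta(y)=\Fr_Q(y)$ is
equivalent to
\begin{equation}\label{fixed}
s_y\,c=\sigma_Q\,s_y.
\end{equation}
Take the least $i$ for which Lemma~\ref{LW} applies to all $Y\in\Theta$, with
a common $\delta\ll\Delta^2$. Then $Q\leq\Delta^{O(1)}$, and each $Y^\flat$
contains between $Q^d/2$ and $2Q^d$ solutions of (\ref{fixed}). The sets
$Y^\flat$ are disjoint. So the set $\cP$ of all these solutions has at most
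$2\Delta Q^d$ elements, and a proportion at least $w/4$ of them lie in~$\cY$.

Let $y\in\cP$ and $\tau\in\Gal_{LL_y}$. By Corollary~\ref{together},
$Y_{\tau y}$ is in $\Theta$. Also $\tau\tilde y\notin B$. Finally $\tau y$
satisfies (\ref{fixed}), because $\tau$ commutes with $c$, and commutes with
$\sigma_Q\in\Gal_{E_y}$ on the orbit of $s_y$. So $\cP$ is a disjoint union
of orbits $\Gal_{LL_y}\,y$. In one of them, a proportion at least $w/4$ of
the points lie in $\cY$. As $[LL_y:\Q]\leq e_0$, a point $y$ of that orbit
has $w_\cY(y)\geq w/(4e_0)$ and
$[\Q(\tilde y):\Q]\leq e_0\,\#\cP\leq\Delta^{O(1)}$.
\end{proof}

\section{Proof of the main theorem}

\begin{prf}{Proof of Theorem~\ref{uniform}}
Put $\eta_d=(\kappa/2)^d\eta$. Call an irreducible closed $V\subset\cA_\Q$
\emph{good} if there is a $z$ with $\tilde z\in V^\circ$ and
$w_{Z_V}(z)\geq\eta_{\dim V}$. A good $V$ has a canonical component inside
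$Z$, so its geometric components are special, of dimension at most $\dim Z$.
If $w_Z(z)\geq\eta$, then $\Gal_\Q\,\tilde z$ is good, so $\tilde z$ lies on
a maximal good subvariety.

Let $H_0=C_0\deg Z/\eta$, with $C_0$ a large constant, and use the sets
$\cV_H$ of Corollary~\ref{list}. It suffices to prove that every maximal good
$V$ belongs to $\cV_{H_0}$. Put $d=\dim V$ and
\[
H=\max\bigl(H_0,(\deg V)^{1/(2C_2)}\bigr).
\]
Let $B$ be the union of the $V\cap V_1$, over the $V_1\in\cV_H$ that do not
contain $V$. Both $V$ and $B$ have degree at most $H^{3C_2}$.
Proposition~\ref{smallpoint}, with $\cY=Z_V$, gives a $y$ with
$\tilde y\in V-B$, with $w_Z(y)\geq\kappa\eta_d$, and with
$[\Q(\tilde y):\Q]\leq H^{O(1)}$. By Lemma~\ref{height} we have
$\hgt(\tilde y)\ll H^{1/2}$. For $C_0$ large, it follows that
$\hgt(\tilde y)\leq H$, and also $1/H\leq\kappa\eta_d/2$.

By Corollary~\ref{list} there is a $V_1\in\cV_H$ with
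$\tilde y\in V_1^\circ$ and
$w_{Z_{V_1}}(y)\geq\kappa\eta_d/2=\eta_{d+1}$. Since $\tilde y\notin B$, we
have $V\subset V_1$. If this inclusion were strict, then $V_1$ would be good,
against the maximality of $V$. So $V\in\cV_H$, and $\deg V\leq H^{C_2}$. This
rules out $\deg V=H^{2C_2}$. Hence $H=H_0$, and $V\in\cV_{H_0}$.
\end{prf}

\begin{prf}{Proof of Theorem~\ref{main}}
Points of $U$ are special and are $e$-orbits for some $e$, so we may assume
in both directions that the dimension is positive.

Choose points $z_i\in Z_1\cap U$ from the given $e$-orbits, in such a way
that every proper closed subset of $Z_1$ contains only finitely many terms of
the sequence. By (\ref{anylift}) there are number fields
$L_i\supset E_{z_i}$ of bounded degree with $\Gal_{L_i}z_i\subset Z$. Let
$V\subset\cA_\Q$ be minimal among the closed subsets that contain infinitely
many $\tilde z_i$. It is irreducible. After passing to a subsequence, all
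$\tilde z_i$ are in $V^\circ$, and all $Y_{z_i}$ are equal to one canonical
component $Y$. The $z_i$ are still dense in $Z_1$, so $Z_1\cap U\subset Y$.

Take $T=\tilde Y$ in \S\ref{sec:hecke}. If $\tau$ fixes $L_GL_{z_1}L_{z_i}$
and the point $\tilde z_1$, then Corollary~\ref{together} gives
\begin{equation}\label{stay}
\tau z_i\in Y_{\tau z_i}=Y_{\tau z_1}=Y.
\end{equation}
Hence $w_{Z\cap Y}(z_i)$ is bounded away from $0$. Suppose that
$Y\not\subset Z$. The union of the Frobenius conjugates of $Z\cap Y$ then has
dimension less than $\dim V$. By Theorem~\ref{uniform}, the $\tilde z_i$ lie
in a closed subset of dimension less than $\dim V$, contrary to the choice of
$V$. So $Y\subset Z$, and $Z_1\cap U=Y$.

Conversely, let $Y$ be special, and let $V$ be the union of the conjugates of
$\tilde Y$. The points $z_i$ of $Y$ with $\tilde z_i\in V^\circ$ are dense in
$Y$. By (\ref{stay}), each of them lies in an $e$-orbit contained in $Y$,
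with $e$ independent of~$i$.
\end{prf}

\begin{prf}{Proof of Corollary~\ref{modular}}
Let $\mathcal B$ be the moduli scheme over $\Z_{(p)}$ of $g$-tuples of
elliptic curves with level $N$ structures that have the same Weil pairing.
The map $\pi_1\colon\mathcal B\to\A^g$ is finite, flat and surjective. The
product map $\pi_2\colon\mathcal B\to\cA$ is finite. It is injective on
geometric points, because the decomposition of a principally polarised
abelian variety into indecomposable factors is unique, and the level
structure orders the factors. So $\pi_2\pi_1^{-1}Z$ is the closure of a union
of $e$-orbits, and each component $Z_1$ of $Z$ is the image of one of its
components. That component meets $U$ if no coordinate is a supersingular
constant on $Z_1$. By Theorem~\ref{main} its ordinary locus $Y$ is special.
Canonical lifts of products are products, so $\tilde Y$ lies in the image of
$\pi_2$. Then $\pi_1\pi_2^{-1}\tilde Y$ is a special subvariety of dimension
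$\dim Z_1$ whose reduction contains~$Z_1$.
\end{prf}

\begin{Remark}\label{counter}
Outside $U$ the conclusion of Theorem~\ref{main} fails, already for $g=2$ and
$e=1$. Choose distinct real quadratic fields $F_1,F_2,\dots$ in which $p$
splits. Let $E_i$ be a CM extension of $F_i$ in which one prime above $p$
splits and the other is inert. Then $E_i$ is not Galois over $\Q$, so its
only subfields are $\Q$, $F_i$ and $E_i$. Let $x_i$ be a point with CM by an
order of $E_i$, and let $Z$ be the closure of the reductions of all
$\Gal_\Q\,x_i$. By the Shimura--Taniyama formula these reductions have slopes
$0,\frac12,\frac12,1$. So no power of their Frobenius is totally real. Every
power therefore generates $E_i$, and by Tate's theorem their endomorphism
algebra is~$E_i$.

It follows that $Z$ is infinite and misses $U$, and that a component $Z_1$ of
positive dimension contains points belonging to infinitely many $i$. Suppose
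that $Z_1$ is a component of the reduction of a special subvariety $T$. Since
$U$ is dense in $\cA_k$, we have $\dim T<3$. A complex abelian surface with
endomorphism ring $\Z$ has Mumford--Tate group $\GSp_4$, so the generic
endomorphism algebra on $T$ is not $\Q$. By specialisation it embeds in
infinitely many $E_i$, which is impossible.

A statement for all of $\cA_k$ would thus have to allow more subvarieties,
presumably the closures of central leaves of special subvarieties. We do not
prove such a statement.
\end{Remark}

\end{document}
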